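\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\Gamma}
\newcommand{\bdy}{\partial}
\newcommand{\ttimes}{\mathbin{\widetilde{\times}}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Stable equivalence of open books on nonorientable 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected $3$-manifold, orientable or not. We show that two open books for $M$ become isotopic after Hopf plumbings if and only if they have the same Euler structure, and that every Euler structure occurs. This extends the theorem of Giroux and Goodman to nonorientable manifolds, where the contact geometry behind their proof does not exist. Our argument uses no contact geometry, so it also gives a purely topological proof of Harer's conjecture on fibered links.

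As applications, we determine which stable classes contain a monodromy that is a product of Dehn twists, and we give a complete set of moves for open books, including a move asked for by Miller and Ozbagci. We also classify the relative trisections of a $4$-manifold with connected boundary up to stabilization, and we determine which open books stably bound a Lefschetz fibration on a given $2$-handlebody.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Plumbing a Hopf band to the page of an open book produces a new open book for the same $3$-manifold. We call the result of finitely many such plumbings, with bands of either handedness, a \emph{stabilization}. Harer \cite{ha2} conjectured that all fibered links in $S^3$ are related by plumbing and deplumbing. Giroux and Goodman \cite{gg} proved more: \emph{two open books for a closed oriented $3$-manifold have isotopic stabilizations if and only if their plane fields are homologous.} Their proof combines the Giroux correspondence \cite{gi2} with Eliashberg's classification of overtwisted contact structures \cite{el}. These results are the standard tools for matching Lefschetz fibrations along their boundaries \cite{ef} and for comparing relative trisections \cite{cimt}.

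Closed nonorientable $3$-manifolds also have open books, by a theorem of Berstein and Edmonds \cite{be}. Using Lefschetz fibrations, Miller and Ozbagci \cite{mo} showed that the monodromy can be taken to be a product of Dehn twists. Since these manifolds carry no contact structures, the stable classification has remained open. Ozbagci \cite{oz2} observed that an open book whose monodromy is a crosscap slide shares no stabilization with one whose monodromy is a product of Dehn twists. Miller and Ozbagci deduced that the uniqueness theorem for relative trisections fails without orientability. They pointed to the missing analogue of the Giroux--Goodman theorem as an obstacle to the theory, and asked for a move that takes the monodromy out of the twist subgroup \cite[Sections 3 and 4]{mo}. The uniqueness problem for relative trisections is also raised by Miller and Naylor \cite{mn}.

In this paper we settle the classification. Recall that Turaev's \emph{Euler structures} on a closed $3$-manifold $M$ form an affine space over $H_1(M;\Z)$ \cite{tu}. In Section~\ref{sec:euler} we assign an Euler structure $e(P)$ to the open book with page $P$, without using an orientation.

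\begin{theorem}\label{thm:main}
Let $M$ be a closed connected $3$-manifold, orientable or not. Two open books for $M$, with pages $P$ and $P'$, have isotopic stabilizations if and only if $e(P)=e(P')$. Every Euler structure on $M$ comes from an open book.
\end{theorem}

For oriented $M$ this is the theorem of Giroux and Goodman (see Remark~\ref{rem:oriented}). We do not use their theorem, even for $S^3$. Thus we also obtain a topological proof of Harer's conjecture. The search for such a proof is discussed by Bode and Hsueh \cite{bh}.

Ozbagci's obstruction turns out to be the image of the Euler structure under $w_1$. Let $\delta(P)=\pm1$ denote the determinant of the monodromy acting on $H_1(P;\R)$.

\begin{theorem}\label{thm:det}
For any two open books for $M$,
\[
\delta(P')=(-1)^{\langle w_1(M),\,e(P')-e(P)\rangle}\,\delta(P).
\]
If $M$ is nonorientable, each value of $\delta$ is taken by infinitely many stable classes, and $\delta(P)=1$ if and only if the monodromy of some stabilization of $P$ is a product of Dehn twists.
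\end{theorem}

Next we describe a move which changes the Euler structure. Let $K$ be a knot transverse to the pages and meeting each of them once. \emph{Threading} the open book along $K$ means removing from $P$ a small disk around $K\cap P$ and attaching to the new boundary circle a band that follows $K$ (Definition~\ref{def:thread}). If $K$ is orientation-preserving, this is the move $\bdy U$ of Piergallini and Zuddas \cite{pz}, which adds two holes with opposite boundary twists. If $K$ is orientation-reversing, it adds one hole and one crosscap and changes the sign of $\delta$. This is a move of the kind requested in \cite{mo}.

\begin{theorem}\label{thm:moves}
Any two open books for $M$ are related by a single threading, followed by Hopf plumbings and deplumbings. They are related by Hopf plumbings, $\bdy U$ moves and their inverses if and only if they have the same $\delta$.
\end{theorem}

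For oriented manifolds, complete sets of moves were given in \cite{ha2,pz}.

\begin{example}
The stable classes of open books for $S^2\ttimes S^1$ are indexed by $\Z$. All of them arise by threading the open book whose page is the M\"obius band. The even classes are represented by open books whose page is a projective plane with three holes. The odd classes are represented by open books whose page is a Klein bottle with two holes, and none of these classes contains a product of Dehn twists.
\end{example}

We give two applications in dimension four. The first is a uniqueness theorem for relative trisections.

\begin{corollary}\label{cor:tri}
Let $X$ be a compact connected $4$-manifold with nonempty connected boundary. Relative trisections of $X$, up to isotopy and interior and relative stabilization, are in bijection with Euler structures on $\bdy X$.
\end{corollary}

The second adds control of the boundary to the existence theorems of Harer \cite{ha1} and of Miller and Ozbagci \cite[Theorem 1.1]{mo}. Here a Lefschetz fibration has fibers with nonempty boundary, and no orientation condition is imposed at the critical points.

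\begin{corollary}\label{cor:lef}
Let $W$ be a connected $4$-dimensional handlebody whose handles have index at most two. The Euler structures of the open books induced on $\bdy W$ by Lefschetz fibrations $W\to D^2$ form exactly one orbit of
\[
\ker\big(H_1(\bdy W;\Z)\to H_1(W;\Z)\big).
\]
An open book for $\bdy W$ has a stabilization induced by such a fibration if and only if its Euler structure lies in this orbit.
\end{corollary}

Although no contact structure appears in the proof of Theorem~\ref{thm:main}, its vocabulary comes from convex surface theory. Our divided Morse functions are the topological data underlying Giroux's convex Morse functions \cite{gi1}. Bypasses are due to Honda \cite{ho}. For their description by two handles and their relation to Hopf plumbing, see \cite{hkm,oz1}. The closest earlier arguments are Huang's proof of Eliashberg's theorem by bypass triangles \cite{hu} and the approach of Licata and V\'ertesi to the Giroux correspondence through Heegaard splittings \cite{lv}. The difference here is that bypasses of both handedness are allowed. Every bypass then becomes invertible, and we show directly that a loop of bypasses is determined by a homology class. The Reidemeister--Singer theorem reduces Theorem~\ref{thm:main} to this fact.

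\section{Open books and Euler structures}\label{sec:euler}

Throughout, $M$ is a smooth closed connected $3$-manifold, and homology has integer coefficients unless stated otherwise. We identify an open book with a cooriented page $P\subset M$, which determines the fibration up to isotopy. A connected cooriented surface with nonempty boundary is a page exactly when the manifold obtained by cutting along it is a product between its two faces.

Let $P\subset M$ be a cooriented surface, and let $\Delta$ be an embedded disk that meets $P$, without tangency, exactly in an arc $a\subset\bdy\Delta$ properly embedded in $P$. Attach a thin band to $P$ along the rest of $\bdy\Delta$, so that the new surface makes one full twist relative to $\Delta$. This is \emph{Hopf plumbing} along $a$. If $P$ is a page then so is the new surface, and the monodromy is composed with a Dehn twist \cite{st,oz2}. Two open books are \emph{stably equivalent} if they are related by isotopies, plumbings and deplumbings.

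The core of a band plumbed to a page can be placed in the opposite page, so the plumbing may be regarded as taking place on either side of $P$. Two plumbings can therefore be performed simultaneously, on opposite sides, and the result is a plumbing of each. By induction, stably equivalent open books have isotopic stabilizations.

Let $\xi$ be a vector field on $M$ with nondegenerate zeros. An \emph{Euler chain} for $\xi$ is a $1$-chain $Z$ with $\bdy Z=-\sum_p \ind_p(\xi)\,p$. The difference of two pairs $(\xi,Z)$ and $(\xi',Z')$ is
\[
[Z'-Z+\tau]\in H_1(M),
\]
where $\tau$ is the trace of the zeros of a generic homotopy from $\xi$ to $\xi'$, oriented by their indices. An \emph{Euler structure} is a class of pairs with difference zero.

\begin{definition}\label{def:euler}
Let $P_0=P$ and $P_1$ be opposite pages, and let $M_+$ be the half of $M$ swept out in the positive direction from $P_0$ to $P_1$. Identify $M_+$ with $P\times[0,1]$, pinched along the binding. Choose a vector field $v$ on $P$ that has nondegenerate zeros and points outward along $\bdy P$. Let $\xi$ be a vector field with nondegenerate zeros that equals $v$ on $P_0$ and $-v$ on $P_1$, and is elsewhere transverse to the pages, running from $P_0$ to $P_1$ in both halves of $M$. Then $e(P)$ is the class of
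\[
\Big(\xi,\ \sum_p \ind_p(v)\,\{p\}\times[0,1]\Big).
\]
\end{definition}

A homotopy of $v$ changes this pair by the boundary of the product of its trace with $[0,1]$. So $e(P)$ depends only on the isotopy class of the open book.

The following description, in the spirit of Neumann and Rudolph \cite{nr}, is needed only for the applications. Let $F\colon M\to\C$ vanish transversely along the binding and have the fibration as its argument. Then
\[
\Phi_F\colon TM\oplus\R\to\C,\qquad \Phi_F(u,s)=dF(u)+sF,
\]
is surjective at every point. The space of linear surjections $\R^4\to\C$ is homotopy equivalent to $S^2\times S^3$. The primary obstruction to a homotopy between two surjective bundle maps is thus a class in $H^2(M;\Z^{w_1})\cong H_1(M)$. It is represented by the curve along which a generic homotopy fails to be surjective.

\begin{lemma}\label{lem:frame}
Up to a universal sign, the primary obstruction between $\Phi_F$ and $\Phi_{F'}$ is $e(P')-e(P)$.
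\end{lemma}

\begin{proof}
Write $F=\rho e^{i\theta}$, with $M_+=\{|\theta|\le\pi/2\}$. Choose $\rho$ to be independent of $\theta$ near $M_+$, and Morse on the pages there. By making $\rho$ nearly constant away from the binding, we arrange that $\bdy_\theta\im F$ has the sign of $\cos\theta$. The gradient of $\im F$ is then a field $\xi$ as in Definition~\ref{def:euler}.

Consider $\Phi_{F-T}$ for $0\le T<\infty$. It fails to be surjective exactly at those critical points of $\rho$ on a page where $T\,\bdy_\theta\im F=\rho^2$. These points trace out each arc of the Euler chain once. After dividing the real part by $T$, the limit as $T\to\infty$ is $(u,s)\mapsto(-s,\ d\im F(u)+s\im F)$. Join this limit to the corresponding one for $F'$ through maps with real part $-s$. This homotopy degenerates along the trace $\tau$ of a homotopy from $\xi$ to $\xi'$, with the orientation given by the indices up to a universal sign. The whole degeneracy cycle is therefore $\pm(Z'-Z+\tau)$.
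\end{proof}

\begin{remark}\label{rem:oriented}
If $M$ is oriented, there is a homotopically unique positive complex structure on $TM\oplus\R$ for which $\Phi_F$ is complex linear. The complex lines in $TM$ give the plane field of the open book. The passage from surjections to complex structures is a fibration with fiber homotopy equivalent to $S^3$, so it is an isomorphism on $\pi_2$. Hence $e(P)=e(P')$ exactly when the plane fields are homologous.
\end{remark}

\section{Divided Morse functions}\label{sec:divided}

A \emph{dividing set} on a compact surface $S$ is a properly embedded $1$-manifold $\G$ together with a decomposition $S=R_+\cup_\G R_-$.

\begin{definition}
A \emph{divided structure} on $M$ consists of a closed surface $C$ separating $M$ into $M_+$ and $M_-$, and a Morse function $f$ with one minimum and one maximum, such that $f$ and $f|_C$ have the same critical points. Each critical point $p$ comes with coordinates in which $M_+=\{z\ge0\}$ and $f-f(p)$ is
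\[
x^2+y^2+z^2,\quad x^2-y^2+z^2,\quad x^2-y^2-z^2\quad\text{or}\quad -x^2-y^2-z^2 .
\]
A \emph{gradient} is an upward gradient-like field tangent to $C$ and Euclidean in these coordinates. It is \emph{good} if no flow line goes from a point of index $2$ to a point of index $1$.
\end{definition}

The surface $C$ cuts a dividing set $\G$ on each regular level. A $1$-handle has both feet on $\G$ and adds a band to each of $R_\pm$. A $2$-handle is attached along a curve meeting $\G$ twice and cuts each of $R_\pm$ along an arc. We use the same terminology on cobordisms.

Suppose that $f$ is \emph{ordered}, so that a \emph{middle level} separates the points of index at most $1$ from the others. This level splits $M$ into a lower handlebody $H_0$ and an upper handlebody $H_1$. Put $P=C\cap H_0$. Every handle of $H_0$ is a handle of $P$ times an interval, so $H_0$ is $P\times[-1,1]$, pinched along $\bdy P$, with faces $R_\pm$. Likewise $H_1$ is a product between $R_+$ and $R_-$. Hence $P$, cooriented into $M_+$, is a page. Every open book arises this way, with $C$ the union of two opposite pages. If a disk in $H_1$ has boundary $a_+\cup a_-$, with arcs $a_\pm\subset R_\pm$, then the monodromy carries one of these arcs, viewed in $P$, to the other.

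In general, the descending manifolds of index $1$ points and the ascending manifolds of index $2$ points lie in $C$. A flow line from index $2$ to index $1$ is therefore a saddle connection on $C$, and a generic gradient is good. Given a good gradient $\xi$, we can rearrange the critical values to make $f$ ordered, keeping $C$ and $\xi$. We obtain a page $P(\xi)$, which is a neighborhood in $C$ of the descending manifolds of the points of index at most $1$. Its isotopy class depends only on $(C,\xi)$.

\begin{proposition}\label{prop:well}
The stable class of $P(\xi)$ is independent of the good gradient $\xi$.
\end{proposition}

\begin{proof}
Gradients form a convex set, and along a path of good gradients the page changes by isotopy. A generic path has finitely many bad members. Each has a single saddle connection on $C$, going from a point $p$ of index $2$ to a point $q$ of index $1$. We compare the pages just before and after such a moment.

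At that moment, rearrange $f$ so that all index $1$ points other than $q$ lie below all index $2$ points. With the minimum, they form a handlebody $Q_0\times[-1,1]$, where $Q_0\subset C$. Let $Q\subset C$ be the union of $Q_0$ and a thin neighborhood of the descending manifolds of $p$ and $q$ in $C$. Thus $Q$ is obtained from $Q_0$ by attaching a Y-shaped ribbon with vertex $p$. Two legs $\ell_1,\ell_2$ follow the descending separatrices of $p$, and the third leg $\ell_3$ passes through $q$. When the connection is broken, the separatrix descending from $q$ passes by $p$ and continues along $\ell_1$ or $\ell_2$. So the two pages are $Q\setminus\ell_2$ and $Q\setminus\ell_1$.

The surface $C$ cuts the descending disk of $p$ into two halves. Extending them vertically through $Q_0\times[-1,1]$ gives embedded disks $\Delta_\pm\subset M_\pm$. Each meets $Q$ exactly in its boundary, which consists of the cores of $\ell_1$ and $\ell_2$ and an arc in $Q_0$.

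Orient a neighborhood of $p$. Form $Q'$ from $Q$ by inserting, near $p$, a right-handed half twist in each of $\ell_1,\ell_2$ and a left-handed half twist in $\ell_3$. The coorientation of $Q_0$ extends over $Q'$. For $i=1,2$, the surface $Q'\setminus\ell_i$ is isotopic to $Q\setminus\ell_i$, because its two half twists cancel.

We claim that $Q'$ is a Hopf plumbing on $Q'\setminus\ell_2$. Near $p$, the cores of $\ell_1$ and $\ell_2$ form a straight axis. The ribbon along this axis has been rotated about it by an angle that increases from $0$ to $2\pi$ and equals $\pi$ near $p$. In a thin tube about the axis, rotate $\Delta_\pm$ by an angle that follows the ribbon from $0$ to $\pi$ along $\ell_1$ and returns to $0$ along $\ell_2$. Cut this rotation off in a slightly thicker tube. At $p$ the two disks then sweep through opposite sides of the axis, so one of them misses $\ell_3$. This disk meets $Q'\setminus\ell_2$ only in an arc of its boundary. The rest of its boundary is the core of $\ell_2$, along which $Q'$ makes one full twist relative to the disk. This proves the claim. By symmetry, $Q'$ is also a Hopf plumbing on $Q'\setminus\ell_1$.
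\end{proof}

We may therefore speak of the stable class of a divided structure. Its Euler structure can be read off without rearranging. Choose a generic vector field $w$ on $M_+$, away from the critical points, that is tangent to the levels and points into $R_+$ along the dividing sets. Near a critical point, take the orthogonal projection of $\bdy_z$ to the levels. The zero set $Z(w)$ is a curve, equal to the positive $z$-axis near each critical point. Orient it so that its intersection number with a level at a zero of $w$ is the index of that zero. In the four local models, $Z(w)$ leaves the points of even index and enters those of odd index. So it is an Euler chain for any gradient.

\begin{lemma}\label{lem:euler}
For a good gradient $\xi$, the pair $(\xi,Z(w))$ represents $e(P(\xi))$.
\end{lemma}

\begin{proof}
The choices of $w$ form a convex set, so the class of the pair is independent of $w$ and is constant under deformations of the structure. We may thus assume that $f$ is ordered and, in the product structures above, has the form $g_0+z^2$ on $H_0$ and $g_1-z^2$ on $H_1$, where $g_0,g_1$ are functions on the page. Take $w$ to be the projection of $\bdy_z$ outside a collar of the middle level. Then $Z(w)$ consists of vertical arcs over the critical points of $g_0$ and $g_1$, joined in the collar by the trace of a homotopy from $-\nabla g_0$ to $\nabla g_1$. Deforming $\xi$ on the upper page from $\nabla g_1$ to $-\nabla g_0$ along this homotopy gives the pair in Definition~\ref{def:euler}.
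\end{proof}

\section{Bypasses of both handedness}\label{sec:bypass}

Let $D$ be a disk meeting a dividing set in three vertical arcs $N_iS_i$, $i=1,2,3$, numbered from left to right, with upper endpoints $N_i$. Let $b$ be a horizontal arc from a point $p_1$ of the first, through a point $p_2$ of the second, to a point $p_3$ of the third. Attach a $1$-handle at $p_1$ and $p_3$, compatibly with an orientation of $D$. The dividing set becomes $N_1S_3$, $S_1N_3$, $N_2S_2$, where the first two arcs run over the handle. Close $b$ up to a curve $c$ by an arc over the handle that crosses the dividing set once, and attach a $2$-handle along $c$. The resulting dividing set is
\begin{equation}\label{eq:states}
\{N_1N_2,\ S_2S_3,\ S_1N_3\}\qquad\text{or}\qquad\{S_1S_2,\ N_2N_3,\ N_1S_3\},
\end{equation}
according as $c$ crosses $N_1S_3$ or $S_1N_3$. The two handles cancel smoothly, so we obtain a divided structure on $D\times[0,1]$. The identification with $D\times[0,1]$ is unique up to isotopy, by Cerf's theorem. We call this structure a \emph{bypass} along $b$.

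The original configuration and the two in \eqref{eq:states} are the three \emph{states} of $D$. Each consists of three parallel arcs, and there is exactly one bypass from each state to each other state. Bypasses preserve $\chi(R_\pm)$.

A \emph{path} on a compact surface $S$ is a finite sequence of isotopies and bypasses of a dividing set, all stationary near $\bdy S$. We regard it as a divided structure on $S\times[0,1]$, an isotopy $\G_t$ corresponding to $C=\bigcup_t\G_t\times\{t\}$. Paths are composed from left to right. The \emph{reverse} $\bar\lambda$ of $\lambda$ runs through the same isotopies and changes of state backwards. A \emph{loop} is a path with equal ends. It can be inserted in any regular level containing $S$ with its dividing set.

Two paths with the same ends are \emph{equivalent}, written $\lambda\approx\lambda'$, if replacing one by the other in a divided structure on a closed $3$-manifold never changes the stable class. We write $1$ for a constant path. Two kinds of equivalence are immediate.
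\begin{enumerate}
\item[(E1)] A nullhomotopic loop of isotopies is equivalent to $1$. An ambient isotopy can be moved past a bypass, carrying the disk of the bypass along.
\item[(E2)] Paths with disjoint supports commute.
\end{enumerate}
Indeed, (E1) changes the structure by an isotopy, and (E2) changes $f$ while keeping $(C,\xi)$ up to isotopy.

We will twice use the following observation. \emph{If a disk $D$ in a regular level meets $\G$ only in arcs, then to study the insertion of a loop on $D$ we may assume that $f$ is ordered and that $D$ lies in the middle level.} The flow lines that start at an index $2$ point or end at an index $1$ point meet our level in finitely many points of $\G$. Change the gradient so as to push these points along $\G$ out of $D$, make it good, and rearrange $f$. Every flow line through $D$ now crosses the middle level, and we slide the loop there along the flow.

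\begin{lemma}\label{lem:sum}
Let $\lambda$ be a loop on a disk whose dividing set is a single arc. Suppose that inserting $\lambda$ in the structure on $S^3$ with two critical points gives a page $A$ stably equivalent to the disk. Then $\lambda\approx1$.
\end{lemma}

\begin{proof}
Insert $\lambda$ in the middle level of an ordered structure with page $P$. All the new bands lie in a ball meeting $P$ in a half-disk, so the new page is the boundary connected sum $P\,\natural\,A$, taken at some point of $\bdy A$. Carry this point along a sequence of plumbings and deplumbings from $A$ to the disk, sliding it along the boundary off any band that is to be removed. This gives a stable equivalence from $P\,\natural\,A$ to $P$.
\end{proof}

A \emph{cap} of a bypass disk $D$ is an arc of $\G$ outside $D$ that joins two adjacent endpoints and cobounds with an arc of $\bdy D$ a disk outside $D$ containing no other part of $\G$. A bypass is \emph{trivial} if $D$ has a cap whose endpoints are joined inside $D$ in neither of the two states. The two dividing sets are then isotopic within a neighborhood of $D$ and the disk of the cap. This neighborhood meets them in two arcs.

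\begin{lemma}\label{lem:trivial}
A trivial bypass is equivalent to this isotopy. Inserting a trivial bypass, followed by the isotopy back, in the middle level of an ordered structure performs a Hopf plumbing. Every Hopf plumbing arises this way.
\end{lemma}

\begin{proof}
By the observation above, the first statement follows from the second. By symmetry, assume that the cap joins $N_2$ to $N_3$ and that its disk lies in $R_-$. Then $c$ crosses $N_1S_3$. The new page is $P\cup h$, where the edges of the band $h$ lie on $N_1S_3$ and $S_1N_3$. Isotope $c$ by sliding $p_2$ through $N_2$, the cap and $N_3$ onto the second edge of $h$. Now $c\cap R_-$ is a cocore of $h$. So $c$ consists of an arc $a$ in the face $R_+$ of $P\times[-1,1]$ and an arc that spirals once around $h\times[-1,1]$. The core of the $2$-handle, extended inward to $a$ and the core of $h$, exhibits $P\cup h$ as a Hopf plumbing along $a$.

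The arc $a$ is isotopic in $R_+$ to the segment $p_1p_2$ of $b$. Any arc in $R_+$ can serve as this segment, if we continue it by a short boundary-parallel arc in $R_-$. Turning left and turning right give mirror images, and hence both handednesses.
\end{proof}

The insertion changes the structure only inside a ball. By Lemma~\ref{lem:euler}, \emph{Hopf plumbing preserves the Euler structure.} It also stabilizes the Heegaard splitting $H_0\cup H_1$, since it creates a cancelling pair of handles.

\begin{lemma}\label{lem:triangle}
Let $j,k,l$ be the three states of a disk $D$, in any order. The loops $j\to k\to j$ and $j\to k\to l\to j$ are equivalent to $1$. In particular, $\lambda\bar\lambda\approx1$ for every path $\lambda$, and $j\to k\to l$ is equivalent to $j\to l$.
\end{lemma}

\begin{proof}
Let $\lambda$ be either loop. By symmetry, let $j=\{N_iS_i\}$ and $l=\{S_1S_2,N_2N_3,N_1S_3\}$. We first isolate $D$ from its surroundings. Take an arc outside $D$ that starts on the second strand just below $S_2$, crosses the first strand just below $S_1$, goes up along the left side of $D$, and ends on the first strand just above $N_1$. The strand $N_1S_1$ gives a cap for a thin neighborhood of this arc, so one of the two bypasses along it is trivial. By \eqref{eq:states}, that bypass joins $S_1$ to $S_2$ by a cap of $D$. The same construction, rotated by $\pi$, joins $N_2$ to $N_3$ by a cap.

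Let $\sigma$ be the composite of these two bypasses. It is equivalent to an isotopy $\iota$ and commutes with $\lambda$, so $\lambda\approx\lambda\sigma\bar\iota\approx\sigma\lambda\bar\iota$. Thus we may assume that $D$ has these two caps. A neighborhood $D'$ of $D$ and the disks of the caps then meets the dividing set in a single arc, in both states $j$ and $k$. The bypasses between $j$ and $k$ are trivial. So $j\to k\to j$ is equivalent to a loop of isotopies of an arc in $D'$, which is nullhomotopic.

For the second loop, by Lemma~\ref{lem:sum} it suffices to consider the following structure on $S^3$. Start with a ball with one dividing circle, split this circle into three by a bypass, merge them again by a bypass, and add a ball.

After the first $1$-handle the page is an annulus $A$. Since the first $2$-handle produces three circles, its attaching curve $a_+\cup a_-$ meets the same component of $\bdy A$ twice. Draw this as the inner circle, with these two points east and west. The curve runs once over the $1$-handle, so $a_+$ and $a_-$ are parallel to complementary halves of the inner circle, say to the northern and southern halves respectively. Let $n$ and $s$ be the midpoints of these halves. After the $2$-handle there are three parallel circles on the sphere: one through $n$, the outer circle of $A$, and one through $s$.

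The second $1$-handle adds a band from $n$ to $s$, which divides the hole of $A$ into a western and an eastern hole. The final page is a pair of pants. The second attaching curve crosses an edge of this band. Which edge it crosses depends only on the handedness of the bypass, and by symmetry we suppose that it is the western one.

All bypass arcs meeting the three circles are related by isotopies preserving the dividing set. By (E1) we may choose the arc that runs from $n$ through the western half of $R_-$ to the outer circle, and then through the western half of $R_+$ to $s$. The two halves of the second attaching curve are then arcs from the western hole to the outer circle that differ by one twist about the western hole. So in the monodromy, which is a product of powers of the three boundary twists, the western exponent is $\pm1$ and the outer exponent is $0$. The eastern exponent is $\pm1$ because the manifold is $S^3$. Hence the page is a boundary connected sum of two Hopf bands, which is a stabilization of the disk.
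\end{proof}

The next proposition takes the place of the classification theorems of contact geometry.

\begin{proposition}\label{prop:sphere}
A path on $S^2$ between two connected dividing sets is equivalent to an isotopy.
\end{proposition}

\begin{proof}
We have $\chi(R_\pm)=1$ along the path. For a bypass disk $D$, the dividing set has three \emph{outer arcs} in $S^2\setminus D$, and there are two possibilities. If the outer arcs are parallel, the numbers of circles meeting $D$ in the three states are $3,1,1$. Otherwise they cut off three disjoint half-disks, which we call \emph{lobes}, and the numbers are $2,2,2$.

Let $m$ be the largest number of circles along the path. If $m=1$, every bypass is trivial and Lemma~\ref{lem:trivial} applies. Otherwise $m\ge3$, and we show how to lower $m$.

Call a bypass arc \emph{merging} if it meets three different circles, and call the two bypasses along it \emph{merges}. Only merges and their reverses change the number of circles. For paths $\mu,\mu'$ with the same initial dividing set, write $\mu\equiv\mu'$ if $\mu'\approx\mu\nu$ for a path $\nu$ that always has fewer than $m$ circles. We prove two claims about a dividing set $\G$ with $m$ circles.

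\smallskip
\emph{Claim 1. Any two merges $\mu,\mu'$ of $\G$ satisfy $\mu\equiv\mu'$.}

For merges along the same arc, this follows from Lemma~\ref{lem:triangle}. Suppose that their arcs $b,b'$ are disjoint. After $\mu$, at least one of the two bypasses along $b'$ does not increase the number of circles, and we may assume that it is $\mu'$. By (E2), the merge $\mu'$ is equivalent to the sequence of bypasses $\mu,\mu',\bar\mu$, so $\mu\equiv\mu'$.

In general we induct on $|b\cap b'|$. Suppose that halves $b_1\subset b$ and $b_1'\subset b'$ intersect in a component $U$ of $S^2\setminus\G$. The ends of $b_1'$ lie on different circles, so one of them is not on the middle circle of $b$. Start at that end, follow $b_1'$ until it first meets $b_1$, and then follow $b$ across its middle circle to its far end. The circle at the far end does not border $U$, because every circle separates $S^2$. So the new arc is merging. After a small push it is disjoint from $b$ and meets $b'$ fewer times than $b$ does. This proves the claim.

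\smallskip
\emph{Claim 2. Let $\beta$ be an isotopy or a bypass from $\G$ to a dividing set $\G'$ with $m$ circles, and let $\mu$ be a merge of $\G$. Then $\beta\mu'\equiv\mu$ for some merge $\mu'$ of $\G'$.}

For an isotopy this is (E1). Suppose that $\beta$ is a bypass whose disk $D$ has lobes. If two lobes contain no circles, their arcs are caps. Then the bypasses between two of the three pairs of states are trivial, and $\beta$ is equivalent to an isotopy by Lemmas~\ref{lem:trivial} and~\ref{lem:triangle}.

So assume that at least two lobes contain circles. If there is a circle outside $D$ and the lobes, or if a lobe contains nested circles, then there is a merging arc outside $D$ that meets one outer arc and two circles disjoint from $D$. A bypass along it is a merge of both $\G$ and $\G'$ and commutes with $\beta$, so Claim 1 finishes this case. In the remaining case, one of $R_\pm$ consists of the annulus between the two circles meeting $D$ and $m-2\ge2$ disks in the lobes. This contradicts $\chi(R_\pm)=1$.

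Finally suppose that the outer arcs are parallel, so that only one circle meets $D$. Choose a circle $O$ disjoint from $D$ and adjacent to an outer arc. There is a bypass arc outside $D$ that starts on $O$, crosses one outer arc and ends on another. A bypass $\sigma$ along it absorbs $O$ and reconnects these two outer arcs, after which $D$ has lobes. The disk of $\sigma$ meets two circles of $\G$ and two of $\G'$, so it has lobes too. By (E2), $\beta$ is equivalent to the sequence $\sigma,\beta,\bar\sigma$, and each of these three bypasses is covered by the previous case. This proves the claim.

\smallskip
Each visit of the path to $m$ circles has the form $\bar\mu\beta_1\cdots\beta_r\mu'$, with $\mu,\mu'$ merges and the $\beta_i$ as in Claim 2. By the two claims, $\beta_1\cdots\beta_r\mu'\equiv\mu$. So the visit can be replaced by a path with fewer than $m$ circles.
\end{proof}

We now show that paths exist whenever Euler characteristics permit, and that on a disk they are unique.

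\begin{lemma}\label{lem:exist}
Let $S$ be a compact connected surface, and let $\G,\G'$ be dividing sets that meet $\bdy S$, agree near $\bdy S$, and have the same $\chi(R_+)$. Then there is a path from $\G$ to $\G'$.
\end{lemma}

\begin{proof}
Adding a \emph{positive spot} means transferring a small disk from the interior of $R_-$ to $R_+$. Negative spots are defined similarly. We read two moves from \eqref{eq:states}.
\begin{enumerate}
\item A bypass whose arc goes from a spot across a strand to a spot erases both spots. Its reverse creates two opposite spots, one on each side of any strand.
\item A bypass whose arc starts on a spot erases the spot and performs a saddle move along the other half of the arc.
\end{enumerate}
A positive spot can be moved from a component $U$ of $R_-$ to a component $U'$ if both border the same component $V$ of $R_+$. To do so, create spots in $U'$ and $V$, move the latter through $V$, and cancel it with the given spot. Since $S$ is connected, positive spots can be moved anywhere, and so can negative ones. Up to paths, the result of adding $p$ positive and $q$ negative spots to $\G$ therefore depends only on $p-q$. Denote it by $\G[p-q]$.

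A generic homotopy of defining functions changes $\G$ into $\G'$ by isotopies, births and deaths of spots, and saddle moves. By (2), up to a path each of these has the same effect as adding at most one spot. The accumulated spots can be kept near $\bdy S$, away from later moves. Hence $\G'$ is joined by a path to some $\G[k]$, and comparing $\chi(R_+)$ gives $k=0$.
\end{proof}

\begin{proposition}\label{prop:local}
On a disk whose boundary meets the dividing set, any two paths with the same ends are equivalent.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:triangle} it suffices to treat a loop $\lambda$. It is stationary on a collar of the boundary. Let $D'$ be the disk bounded by the middle circle of this collar. By Lemma~\ref{lem:exist}, there is a path $\sigma$ on the collar after which the dividing set meets $\bdy D'$ in two points and $\chi(R_+\cap D')=1$. Here the Euler characteristics are adjusted by spots on the two sides of $\bdy D'$. Since $\lambda\approx\sigma\lambda\bar\sigma$ by (E2), we may assume that these conditions hold from the start.

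Lemma~\ref{lem:exist} now gives a path $\nu$ on $D'$ from a single arc to our dividing set. By Proposition~\ref{prop:sphere} and Lemma~\ref{lem:sum}, $\nu\lambda\bar\nu\approx1$. Hence $\lambda\approx1$.
\end{proof}

\section{A nonorientable analogue of the Giroux--Goodman theorem}\label{sec:main}

Let $\lambda$ be a path on $S$. Choose a field $w$ as in Section~\ref{sec:divided}, independent of the level near $\bdy S$ and without zeros there. Inside the ball $D\times[0,1]$ of each bypass, close up $Z(w)$ by an arc joining the two critical points. We call the result the \emph{chain} of $\lambda$. If $\lambda$ is a loop and $w$ is the same at both ends, the chain projects to a cycle on $S$. Its class
\[
[\lambda]\in H_1(S)
\]
is independent of the choices and is additive. It is unchanged by (E1), by (E2), and by replacing a subpath supported in a disk by another path supported in that disk. A gradient of $\lambda$ can be deformed to the vertical field with all zeros remaining in the balls of the bypasses. So by Lemma~\ref{lem:euler}, \emph{inserting $\lambda$ in a divided structure adds the image of $[\lambda]$ to the Euler structure.}

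\begin{proposition}\label{prop:loops}
Let $S$ be a compact connected surface with nonempty boundary, and let $\G$ be a dividing set meeting every boundary component. Every class in $H_1(S)$ is the class of a loop at $\G$. If $[\lambda]=0$, then $\lambda\approx1$.
\end{proposition}

\begin{proof}
We induct on the rank of $H_1(S)$, the case of a disk being Proposition~\ref{prop:local}. Choose a nonseparating proper arc $A$, transverse to $\G$, with one end in $R_+$ and the other in $R_-$. The surface $S'$ obtained by cutting along $A$ satisfies the hypotheses, and intersection with $A$ gives an exact sequence
\[
0\to H_1(S')\to H_1(S)\to\Z\to0 .
\]
Let $N$ be a rectangular neighborhood of $A$, and let $r$ be a path on $N$ whose ends agree near $A$. The \emph{flux} of $r$ is the change of $\chi(R_+)$ in a chosen half of $N\setminus A$. If $w$ is the same near $A$ at both ends, then by the Poincar\'e--Hopf theorem the flux is the intersection number of the chain of $r$ with $A\times[0,1]$. By Lemma~\ref{lem:exist} in the two halves and Proposition~\ref{prop:local} in $N$,
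\begin{equation}\label{eq:flux}
\text{a path on $N$ with zero flux is equivalent to one that is stationary near $A$.}
\end{equation}

Use Lemma~\ref{lem:exist} to create opposite spots in the two halves by a path on $N$, and then to remove them by a path on $S'$. The class of this loop meets $A$ once. With the induction hypothesis, this proves the first statement.

Now let $[\lambda]=0$, and let $N'\subset N$ be a thinner rectangle around $A$. Fragment the isotopies in $\lambda$, and use (E1) to move its bypass disks off $N'$. We may then write $\lambda=\lambda_1\cdots\lambda_k$, where $\lambda_i$ goes from $\G_{i-1}$ to $\G_i$ and is supported either in $N$ or outside $N'$. We may assume that the sides of $N$ and $N'$ are transverse to every $\G_i$. They meet every $\G_i$, since their ends lie in regions of opposite sign.

We inductively choose a path $r_i$ on $N'$ from $\G_i$ to a dividing set that agrees with $\G$ near $A$, in such a way that $\bar r_{i-1}\lambda_i r_i$ is equivalent to a path on $S'$. Put $r_0=1$. If $\lambda_i$ is supported outside $N'$, put $r_i=r_{i-1}$ and use (E2). Otherwise take $r_i$ from Lemma~\ref{lem:exist}. By adding opposite spots to its final dividing set in the two halves of $N'$, we can make the flux of $\bar r_{i-1}\lambda_i r_i$ zero, and then \eqref{eq:flux} applies.

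We obtain $\lambda\approx\lambda'\bar r_k$ with $\lambda'$ a path on $S'$, and none of the modifications has changed $[\lambda]$. Since $[\lambda]\cdot A=0$, the flux of $r_k$ is zero. By \eqref{eq:flux}, $\lambda$ is equivalent to a loop on $S'$ with the same class in $H_1(S)$. Its class in $H_1(S')$ is zero by the exact sequence, and the induction hypothesis applies.
\end{proof}

Next we compare structures on a handlebody $H$, which may be nonorientable. A \emph{disk system} $\mathcal D$ is a family of disjoint proper disks cutting $H$ into one ball. A dividing set $\G$ on $\bdy H$ is \emph{adapted} to $\mathcal D$ if it crosses each curve of $\bdy\mathcal D$ twice and becomes connected after surgery along these curves. A \emph{product structure} on $H$ is a divided structure whose critical points are one minimum and points of index $1$. Its dividing set is adapted to the ascending disks of a generic gradient. Conversely, if $\G$ is adapted to $\mathcal D$, there is a product structure with dividing set $\G$ and ascending disks $\mathcal D$.

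We extend the relation $\approx$ to structures on $H$ with the same dividing set. Any two product structures with dividing set $\G$ are equivalent. Indeed, in both the surface $C\cap H$ is parallel to $R_+$ relative to $\G$, so after an isotopy they have the same surface. The page of any closed extension is this surface together with bands determined by the gradient outside $H$. We write $H(\G)$ for such a structure.

Fix a small disk $E\subset\bdy H$ and let $S$ be the closure of its complement. In the next lemma all disk systems avoid $E$, and all dividing sets meet $E$ in the same single arc, with the same signs.

\begin{lemma}\label{lem:handle}
Let $\G$ and $\G'$ be adapted to disk systems $\mathcal D$ and $\mathcal D'$.
\begin{enumerate}
\item[(a)] If $\mathcal D=\mathcal D'$ and $\lambda$ is a path from $\G$ to $\G'$ that is stationary near $\bdy\mathcal D$, then $H(\G)\lambda\approx H(\G')$.
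\item[(b)] In general, there is a path $\lambda$ on $S$ with $H(\G)\lambda\approx H(\G')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use a product structure with ascending disks $\mathcal D$. Slide $\lambda$ down the flow to a small sphere around the minimum. There it is a path between connected dividing sets, so by Proposition~\ref{prop:sphere} it can be replaced by an isotopy. The result is a product structure with dividing set $\G'$.

(b) There is a sequence of disk systems $\mathcal D=\mathcal D_0,\dots,\mathcal D_k=\mathcal D'$ in which consecutive systems are disjoint. This is the usual surgery argument. After removing circles of intersection, surger a disk $D$ of $\mathcal D$ along an outermost half-disk of $\mathcal D'$. One of the two resulting disks separates the two copies of $D$ in the ball obtained by cutting along $\mathcal D$. Replacing $D$ by it, and the other disks by parallel copies, gives a disjoint disk system with fewer intersections with $\mathcal D'$. This argument needs no orientation and stays away from $E$.

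For $1\le i\le k$ there is a dividing set $\G_i$ adapted to both $\mathcal D_{i-1}$ and $\mathcal D_i$. To construct it, choose a cooriented diameter on every disk of the two systems. Together the systems cut $H$ into balls. On the boundary of each ball, join the diameters, and the arc in $E$ if it is present, into a single cooriented circle. Cutting along just one of the systems gives a boundary connected sum of these balls, so the dividing set on it is connected.

Put $\G_0=\G$ and $\G_{k+1}=\G'$. Then $\G_i$ and $\G_{i+1}$ are both adapted to $\mathcal D_i$, and after an isotopy on $S$ they agree near $\bdy\mathcal D_i$. They have the same $\chi(R_+)$ on $S$ cut along $\bdy\mathcal D_i$, since in both cases $R_+$ becomes a disk after the surgery. Lemma~\ref{lem:exist} gives a path between them on this cut surface, and (a) applies.
\end{proof}

The same argument applies to an upper handlebody, with one maximum and points of index $2$, by sliding paths up the flow. In that case we write $\lambda H(\G)$.

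\begin{proof}[Proof of Theorem~\ref{thm:main}]
We saw after Lemma~\ref{lem:trivial} that stabilization preserves $e$. Conversely, suppose that $e(P)=e(P')$. By the Reidemeister--Singer theorem, any two Heegaard splittings of $M$, with their handlebodies ordered, become isotopic after stabilization. See \cite[Theorems 1.1 and 1.3]{la} for a proof that does not assume orientability. Since Hopf plumbing stabilizes the splitting, we may assume that the two open books come from ordered structures
\[
H_0(\G)H_1(\G)\qquad\text{and}\qquad H_0(\G')H_1(\G')
\]
on the same splitting $M=H_0\cup_\Sigma H_1$. After an isotopy, $\G$ and $\G'$ agree on a small disk $E\subset\Sigma$ that meets them in one arc and avoids the four disk systems. Let $S$ be the closure of $\Sigma\setminus E$. By Lemma~\ref{lem:handle}(b), there are paths $\lambda_0,\lambda_1$ on $S$ with
\[
H_0(\G')\approx H_0(\G)\lambda_0,\qquad H_1(\G')\approx\lambda_1H_1(\G).
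\]
So $P'$ lies in the stable class of $H_0(\G)\,\lambda\,H_1(\G)$, where $\lambda=\lambda_0\lambda_1$ is a loop. The image of $[\lambda]$ in $H_1(M)$ is $e(P')-e(P)=0$.

Let $\mathcal D_i$ be the disk system of $H_i$ to which $\G$ is adapted, and let $S_i$ be $S$ cut along $\bdy\mathcal D_i$. The kernel of $H_1(S)\to H_1(M)$ is generated by $\bdy E$ and the curves of $\bdy\mathcal D_0$ and $\bdy\mathcal D_1$. So Proposition~\ref{prop:loops} gives loops $\mu_i$ on $S_i$ with $[\mu_0\lambda\mu_1]=0$ in $H_1(S)$, and it then gives $\mu_0\lambda\mu_1\approx1$. By Lemma~\ref{lem:handle}(a), inserting $\mu_0$ and $\mu_1$ next to the two handlebodies does not change the stable class. Hence $P'$ is stably equivalent to $P$.

Finally, $M$ has some open book \cite{be,mo}, and $H_1(S)\to H_1(M)$ is onto. Inserting the loops of Proposition~\ref{prop:loops} realizes every Euler structure.
\end{proof}

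\section{Moves, trisections and Lefschetz fibrations}\label{sec:appl}

\begin{definition}\label{def:thread}
Let $K$ be an oriented knot, disjoint from the binding and positively transverse to the pages, that meets $P$ once. Represent the monodromy by a map $\phi$ preserving a disk $d\subset P$, so that the mapping torus $U$ of $d$ is a neighborhood of $K$. Remove a smaller open disk $d'\subset d$ from $P$. Attach a band that leaves $\bdy d'$ at a point $s$ on the positive side of $P$, runs once around $U$ parallel to $K$, and returns from the negative side to the opposite point $n\in\bdy d'$. The twisting of the band is arbitrary, provided that the coorientation extends. The new surface $P'$ is obtained by \emph{threading} along $K$.
\end{definition}

\begin{proposition}\label{prop:thread}
Put $\varepsilon=(-1)^{\langle w_1(M),[K]\rangle}$. Then $P'$ is a page, $\delta(P')=\varepsilon\,\delta(P)$, and $e(P')-e(P)=\pm[K]$, with a sign that depends only on $\varepsilon$.
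\end{proposition}

\begin{proof}
Cut $U$ along $P'\cap U$. In the result, the hole $d'$ gives a disk with boundary $a_+\cup a_-$. Here $a_+$ lies in the positive face, parallel to the half of $\bdy d'$ around $n$, and $a_-$ lies in the negative face, parallel to the half around $s$. Cutting along this disk leaves $d\times[0,1]$ minus a neighborhood of a vertical arc. The two faces have become annuli containing $\bdy d\times\{0\}$ and $\bdy d\times\{1\}$, so this solid torus is a product between them. Regluing the disk, we see that $P'$ is a page. Its fibration agrees with the old one outside $U$, and its monodromy $\phi'$ takes one of the arcs $a_\pm$ to the other.

Let $P^\circ$ be the closure of $P\setminus d$, on which $\phi'=\phi$. The kernel of the surjection $H_1(P^\circ;\R)\to H_1(P;\R)$ is the line spanned by $[\bdy d]$, on which $\phi$ acts by $\varepsilon$. So the determinant on $H_1(P^\circ;\R)$ is $\varepsilon\,\delta(P)$. The quotient $H_1(P';\R)/H_1(P^\circ;\R)$ is spanned by a curve running once over the band. If $a_+$ and $a_-$ are cooriented so as to agree at their endpoints, this curve crosses each of them once, with the same sign. Hence $\phi'$ acts trivially on the quotient, and $\delta(P')=\varepsilon\,\delta(P)$.

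By Lemma~\ref{lem:frame}, $e(P')-e(P)$ is the image of a relative obstruction class $k[K]\in H_1(U)\cong\Z$. The integer $k$ depends only on the two fibrations inside $U$. Different twistings of the band are related by twisting $U$ along a meridian disk, which preserves the old pages and acts trivially on $H_1(U)$. So $k$ depends only on $\varepsilon$, and it suffices to compute one example for each value.

Take the open book for $S^2\times S^1$ or $S^2\ttimes S^1$ whose page is an annulus or a M\"obius band. Let $\gamma\subset R_-$ be a core curve passing near the binding. Insert the following loop in the middle level: create two opposite spots by a bypass, drag the positive one around $\gamma$, and cancel them by the reverse bypass. The positive spot carries one zero of $w$, of index $1$, so the class of the loop is $[\gamma]$. By (E1) we may perform the second bypass before the isotopy, along an arc that follows $\gamma$. As in the proof of Lemma~\ref{lem:triangle}, the first bypass makes a hole in $P$. The second attaches a band that starts at $n$, follows $\gamma$ along the negative face, passes around the binding, and returns along the positive face to $s$. This is a threading along a knot homotopic to $\gamma^{\pm1}$. Since $[\gamma]$ generates $H_1(M)\cong\Z$, we get $k=\pm1$.
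\end{proof}

If $\varepsilon=1$, then $P'\cap U$ is a pair of pants, and the arcs $a_\pm$ show that $\phi'$ twists once about each of the two new boundary components, in opposite senses. Any twisting about $\bdy d$ can be absorbed in the choice of $\phi$. This is the move $\bdy U$ of \cite{pz}. If $\varepsilon=-1$, then $P'\cap U$ is a M\"obius band with a hole.

\begin{proof}[Proof of Theorems~\ref{thm:det} and~\ref{thm:moves}]
The map $\pi_1(P)\to\pi_1(M)$ is onto. Letting a meridian of the binding run along a loop in the page as it crosses the pages, we see that every class in $H_1(M)$ is represented by a knot $K$ as in Definition~\ref{def:thread}. Given $P$ and $P'$, Proposition~\ref{prop:thread} thus provides a threading of $P$ with Euler structure $e(P')$. By Theorem~\ref{thm:main} it is stably equivalent to $P'$.

Dehn twists act on homology with determinant $1$, so $\delta$ is a stable invariant. The formula for $\delta(P')$ now follows from Proposition~\ref{prop:thread}. If $\delta(P)=\delta(P')$, the threading is a $\bdy U$ move, and conversely $\bdy U$ moves preserve $\delta$. This proves Theorem~\ref{thm:moves}.

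If $M$ is nonorientable, then $H_1(M)$ is infinite and $w_1(M)\ne0$, so both values of $\delta$ occur infinitely often. The page is nonorientable, and after plumbing it has genus at least three. For such a surface the subgroup generated by Dehn twists has index two in the mapping class group \cite{stu}. Since a crosscap slide has determinant $-1$, this subgroup is the kernel of the determinant. This completes the proof of Theorem~\ref{thm:det}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tri}]
We use two results of Gay and Kirby \cite{gk} and Castro \cite{ca}. For their use without orientability, see \cite[Section 6]{mn} and \cite[Section 3]{mo}. First, every open book for $\bdy X$ is induced by a relative trisection of $X$. Second, two relative trisections of $X$ become isotopic after interior and relative stabilizations if and only if their open books become isotopic after Hopf plumbings. Now apply Theorem~\ref{thm:main}.
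\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lef}]
Put $M=\bdy W$ and $L=\ker(H_1(M)\to H_1(W))$. The differential of a Lefschetz fibration $\pi\colon W\to D^2$ is surjective outside finitely many points. On $TW|_M=TM\oplus\R$ it is homotopic through surjections to $\Phi_F$, where $F=\pi|_M$. For two fibrations, the obstruction class of Lemma~\ref{lem:frame} therefore extends to a class in $H^2(W;\Z^{w_1})\cong H_2(W,M)$. So the two Euler structures differ by an element of $L$.

Conversely, take a Lefschetz fibration on $W$ as constructed in \cite{ha1,ef} and \cite[Theorem 1.1]{mo}. In that construction we can make every vanishing cycle run once over a stabilization band, by adding two framing stabilizations of opposite sign where needed. Thus every vanishing cycle crosses some proper arc exactly once. If the cycle separates, plumbing along this arc makes it nonseparating, and the new vanishing cycle is nonseparating as well. So we may assume that all the vanishing cycles $\gamma_i$ are nonseparating in the fiber $P$.

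The group $L$ is generated by the belt circles $m_i$ of the corresponding $2$-handles. A point $x\in P$ off the vanishing cycles gives a section $\{x\}\times D^2$, whose boundary $K$ is an orientation-preserving knot as in Definition~\ref{def:thread}. If $x$ is close to $\bdy P$, then $[K]=0$. Replace one cycle $\gamma_i$ by its image under an isotopy of $P$ that drags $x$ around a loop $\eta$. This does not change the fibration, but it changes the section. The knot $K$ now runs along $\eta$ just before the page containing $\gamma_i$, and back just after it. So $[K]$ changes by $\pm(\eta\cdot\gamma_i)m_i$. Since each $\gamma_i$ is two-sided and nonseparating, $[K]$ can be made any element of $L$.

Now replace a neighborhood $d\times D^2$ of the section by the Lefschetz fibration whose fiber is $d$ with two holes and whose vanishing cycles are parallel to the holes, with opposite handedness. This is the move $U$ used in \cite{pz}. The new piece is a double stabilization of the trivial fibration, hence a $4$-ball, and $\bdy d$ is an unknot in its boundary with page framing zero. So the piece is diffeomorphic to $d\times D^2$ relative to $\bdy d\times D^2$, and the total space is still $W$. The open book has been threaded along $K$. By Proposition~\ref{prop:thread}, the whole orbit is realized.

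Every Hopf plumbing on the boundary extends to a stabilization of the Lefschetz fibration, by adding a cancelling pair of handles. The last statement therefore follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
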